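\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\inter}{int}
\def\bR{\mathbb{R}}
\def\bS{\mathbb{S}}
\def\bT{\mathbb{T}}
\def\bZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cW{\mathcal{W}}
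\def\Zin{Z_{\rm in}}
\def\Zout{Z_{\rm out}}

\begin{document}

\title[Strictly ergodic diffeomorphisms with positive entropy]{Strictly ergodic diffeomorphisms\\ with positive entropy in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed oriented three-manifold with a fixed point free circle action, for example $\bT^3$ or $\bS^3$, carries a $C^\infty$ diffeomorphism which is minimal, uniquely ergodic, and has positive topological entropy. All exceptional sets of such a map are empty, whereas on surfaces the exceptional set of a point always has full entropy. This answers a question of Herman in the smallest dimension that is not excluded by Katok's horseshoe theorem.
\end{abstract}

\keywords{topological entropy, exceptional sets, minimality, unique ergodicity}
\subjclass[2020]{37B40, 37C05, 37C40, 37B05}
\maketitle
\tableofcontents

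\section{Introduction}

Chaotic smooth systems tend to have many atypical orbits. For a hyperbolic automorphism of a torus almost every orbit is equidistributed, and yet the points whose orbits stay away from a given point form a set of full dimension and full entropy. On surfaces the statement about entropy needs no hyperbolicity assumption: positive entropy produces horseshoes, and horseshoes produce exceptional orbits.

We show here that this mechanism fails completely in the next dimension. A smooth diffeomorphism of a three-manifold can have positive entropy while all of its orbits are dense and have the same distribution.

We first fix some terminology. Let $f$ be a homeomorphism of a compact metric space, $h(f)$ its topological entropy, and $\omega_f(x)$ the $\omega$-limit set of a point $x$. The map $f$ is \emph{minimal} if every forward orbit is dense, \emph{uniquely ergodic} if it has only one invariant Borel probability measure, and \emph{strictly ergodic} if it has both properties. We use the following notions from~\cite{Dol97,CamGel}.

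\begin{definition}[Exceptional sets]
The \emph{exceptional set} $E_f^+(A)$ of a set $A$ consists of the points whose forward orbit has closure disjoint from $A$. The \emph{limit exceptional set} $I_f^+(A)\supset E_f^+(A)$ consists of the points $x$ with $\omega_f(x)\cap A=\emptyset$.
\end{definition}

\subsection{Main results}

Our main result is the following.

\begin{maintheorem}\label{the:main}
Let $M$ be a closed connected oriented three-manifold which admits a smooth circle action without fixed points. For every $H>0$ there is a strictly ergodic $C^\infty$ diffeomorphism $f$ of $M$ with $h(f)\ge H$.
\end{maintheorem}

This applies to $\bT^3$, to $\bS^3$, and to every oriented circle bundle over a closed oriented surface.

Campos and Gelfert~\cite{CamGel} proved that for a $C^{1+\varepsilon}$ diffeomorphism of a compact surface the set $E^+_f(A)$ has full entropy whenever $A$ has entropy less than $h(f)$. They also proved that its Hausdorff dimension is at least the \emph{dynamical dimension} of $f$, the supremum of the dimensions of ergodic measures with positive entropy, whenever $A$ has dimension less than this number. Neither statement extends to dimension three, even if $A$ is a single point.

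\begin{corollary}\label{cor:exc}
Every manifold as in Theorem~\ref{the:main} carries a $C^\infty$ diffeomorphism $f$ with positive entropy and positive dynamical dimension such that $E_f^+(A)=I_f^+(A)=\emptyset$ for every nonempty set $A$.
\end{corollary}

Theorem~\ref{the:main} also determines the dimensions in which such systems exist.

\begin{maintheorem}\label{the:dim}
The torus $\bT^d$ carries a strictly ergodic $C^\infty$ diffeomorphism with positive entropy if and only if $d\ge3$. A strictly ergodic $C^\infty$ flow with positive entropy exists on some closed $d$-manifold if and only if $d\ge4$.
\end{maintheorem}

\begin{remark}
The construction does not preserve volume, and we do not know whether the invariant measure in Theorem~\ref{the:main} can be smooth.
\end{remark}

\subsection{Previous results on exceptional sets and related topics}

Exceptional sets are known to be large under various hyperbolicity assumptions. We refer to Urba\'nski~\cite{Urb91} and Dolgopyat~\cite{Dol97} for expanding and Anosov systems, to Wu~\cite{Wu16} for partially hyperbolic ones, and to~\cite{CamGel,QuWan} for hyperbolic measures on surfaces and in the average conformal case.

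Herman asked whether a diffeomorphism with positive entropy can be minimal, or even strictly ergodic (see~\cite[p.~141]{Kat80} and the accounts in~\cite{Kat08,BCL07}). Katok~\cite{Kat80} showed that a $C^{1+\varepsilon}$ surface diffeomorphism with positive entropy has horseshoes, so the answer is negative in dimension two. Herman~\cite{Her81} then found a minimal analytic diffeomorphism with positive entropy on a four-manifold. It is not uniquely ergodic.

Without smoothness much more is possible. Strictly ergodic subshifts with positive entropy go back to Hahn and Katznelson~\cite{HahKat67}. Rees~\cite{Ree81} constructed a minimal homeomorphism of $\bT^2$ with positive entropy, and B\'eguin, Crovisier, and Le Roux~\cite{BCL07} obtained strictly ergodic ones. In the smooth category, Fathi and Herman~\cite{FatHer77} used the method of Anosov and Katok~\cite{AnoKat70} to produce strictly ergodic diffeomorphisms on all closed connected manifolds with a fixed point free circle action; these are limits of periodic maps.

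Recently Lin and Tian~\cite{LinTia26} realized prescribed simplices of invariant measures, with prescribed entropy functions, on isolated minimal Cantor sets of smooth diffeomorphisms in every dimension $d\ge3$. Their theorem concerns a proper subsystem, while Theorem~\ref{the:main} has to control every orbit in the manifold.

There is an obstruction which is special to dimension three. Herman's example is a skew product over a rotation of the circle. By a theorem of Sun~\cite{Sun10}, a smooth skew product of positive entropy with \emph{surface} fibers over a rotation has ergodic measures of intermediate entropies. So the diffeomorphism in Theorem~\ref{the:main} cannot be of this form.

\subsection{Essential ingredients for our proofs and organization}

The diffeomorphism is a limit of \emph{models}. A model is periodic outside the orbit of a thickened surface with boundary, its \emph{box}, and has a horseshoe in some slices of the box. We pass from one model to the next as follows.

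(i) We add a slow drift along closed curves that cross the box. An orbit stays for a long time in a slice with return map $G$, and then in a slice with return map $G^{-1}$. The two stays cancel, much as in Wilson's plug~\cite{Wil66}. On a thin set we insert a quarter turn between them, and this creates the next horseshoe.

(ii) The position of a point within one step of the drift, its \emph{phase}, is shifted slightly whenever the orbit leaves the old horseshoe. This restricts the new horseshoe to well distributed words, in the spirit of~\cite{HahKat67}. It also destroys the skew product structure: the new box is a possibly knotted surface with no relation to a cross-section.

(iii) The stays are spread over many ribbons in general position. As a result \emph{every} orbit spends most of its time either in the old horseshoe or near a well distributed periodic orbit.

(iv) A closed curve of the drift may have to cross the box twice, and all of these curves must have the same period. In order not to lose half of the entropy, we place the new horseshoe at such a double crossing.

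The inductive scheme, and the device of moving finitely many flow boxes into a given open set, come from~\cite{AnoKat70,FatHer77}. Unwanted transitions are cancelled with the plugins of Berger, Gourmelon, and Helfter~\cite{BGH}, which we present in Section~\ref{sec:plug}. Section~\ref{sec:models} introduces models and states the inductive step, which is proved in Section~\ref{sec:step}. The main results are derived in Section~\ref{sec:proofs}.

\section{Plugins}\label{sec:plug}

Smooth means $C^\infty$, and $\bT=\bR/\bZ$. For a compact surface $\Sigma$ let $\Diff_0(\Sigma)$ be the group of diffeomorphisms which are supported in the interior and isotopic to the identity through such maps. Smooth families and convergent sequences are required to have their supports in one compact subset of the interior. A \emph{loop} is a smooth family $\gamma\colon\bT\to\Diff_0(\Sigma)$. We fix $r\ge1$.

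Proposition~\ref{pro:insert} below is a skew product version of~\cite[Theorem D]{BGH}, and its proof follows that paper. We include it because we need this form, together with the quantitative Lemma~\ref{lem:shear}.

\begin{definition}
A \emph{plugin} on an interval $I=[w_0,w_1]$ consists of a smooth \emph{speed} $v\colon I\to(0,\infty)$, constant near each endpoint, and a smooth family $\sigma\colon I\to\Diff_0(\Sigma)$, equal to the identity near the endpoints. Let $u(w)=\int_{w_0}^wdw'/v(w')$. The \emph{crossing time} is $u(w_1)$. The \emph{output} is the loop
\[
 t\longmapsto\prod_{i\in\bZ,\ t+i\in u(I)}\sigma\big(u^{-1}(t+i)\big),
\]
where factors with larger $i$ stand to the left. The \emph{size} is $\|v\|_{C^r}$ plus the $C^r$ distance from $(x,w)\mapsto(\sigma(w)x,w)$ to the identity.
\end{definition}

Thus the output is what happens to $x$ when an orbit of $(x,u)\mapsto(\sigma x,u+1)$ crosses $I$.

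\begin{lemma}\label{lem:delay}
There is $C_0=C_0(I,r)$ with the following property. Let $0<s_0,s_1\le s\le1$, and let $v_*$ pass from $s_0$ to $s_1$ by means of a fixed step function on $I$. For every $d\ge0$ there is a speed $v$, equal to $v_*$ near the endpoints, whose crossing time exceeds that of $v_*$ by exactly $d$, and such that
\[
 \|v\|_{C^r}\le C_0s,\qquad v_*/(1+C_0d)\le v\le v_*.
\]
\end{lemma}

\begin{proof}
Take $v=v_*(1-\lambda\chi)$, where $\chi$ is a fixed bump function equal to $1$ on the middle third of $I$ and $\lambda\in[0,1)$. The delay is continuous in $\lambda$, vanishes for $\lambda=0$, and is at least $\frac13|I|((1-\lambda)^{-1}-1)$.
\end{proof}

By this lemma plugins on disjoint subintervals can be joined so that their variables $t$ match, and then their outputs multiply. Call a plugin on $I$ \emph{$s$-adapted} if $v\le s$, if $v=s$ near both endpoints, and if its crossing time equals $|I|/s$ modulo $1$. If the middle third of $I$ carries a plugin of size at most $s$, then $I$ carries an $s$-adapted plugin with the same output and of size at most $C_1s$, where $C_1=C_1(I,r)$.

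We next describe some special flows. Take a small rectangle in a chart. Identify its open horizontal side with $\bR$ by a diffeomorphism which is the identity near the center, and which has absolute value $\exp\exp(1/d)$ at small distance $d$ from an endpoint. In the resulting coordinates $(x_1,x_2)$ put
\[
 b^\mu(x_1,x_2)=(x_1+\mu\phi(x_2),x_2),\qquad
 a^\lambda(x_1,x_2)=(e^{\lambda\chi(x_2)}x_1,x_2),
\]
where $\phi,\chi$ have compact support and $\chi=1$ on the support of $\phi$. The fields $\partial_1$ and $x_1\partial_1$ are flat at the endpoints, so both flows extend smoothly by the identity. They satisfy $a^\lambda b^\mu a^{-\lambda}=b^{e^\lambda\mu}$. We call $b$ a \emph{shear flow}.

\begin{lemma}\label{lem:shear}
Let $b$ be a shear flow and let $\mu_T\colon\bT\to\bR$ be smooth functions whose $C^r$ norms grow at most polynomially in $T$. For large $T$ the loop $t\mapsto b^{\mu_T(t)}$ is the output of a plugin on $I$ with constant speed $T^{-1/2}$, whose size tends to $0$ as $T\to\infty$.
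\end{lemma}

\begin{proof}
Put $s=T^{-1/2}$ and $\lambda=T^{1/4}$, and divide $I$ into thirds. On the first we take $\sigma(w)=a^{-\lambda(\chi(w+s)-\chi(w))}$, where $\chi$ is a fixed step function from $0$ to $1$. The product telescopes to $a^{-\lambda}$, and the size is $O(s\lambda)$. In the same way the last third has output $a^\lambda$. In the middle we apply $b$ for the time $e^{-\lambda}\mu_T(u)(\chi_0(u+1)-\chi_0(u))$, where $\chi_0$ is a step function of unit width in the variable $u$. This has output $b^{e^{-\lambda}\mu_T(t)}$ and size $O(s+e^{-\lambda}s^{-r}\|\mu_T\|_{C^r})$.
\end{proof}

\begin{proposition}\label{pro:insert}
For every $s\in(0,1]$, every null-homotopic loop is the output of an $s$-adapted plugin on $I$ of size at most $C_1s$.
\end{proposition}

\begin{proof}
Call a loop \emph{pluggable} if on every interval it is the output of plugins of arbitrarily small size. It suffices to show that null-homotopic loops are pluggable. Products of pluggable loops are pluggable.

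A constant loop $g$ is pluggable: take a path $g_w$ from $\id$ to $g$ that is constant near its ends, a small constant speed $s$, and $\sigma(w)=g_{w+s}g_w^{-1}$.

Limits of pluggable loops are pluggable. Indeed, fix a small constant speed and let $\gamma$ be a loop close to the identity. Interpolating by means of the exponential map of $\Sigma$, we get a family $g_u$ close to the identity with $g_u=\id$ for $u\le2$ and $g_u=\gamma(u)$ for $u\ge3$. Then $\sigma=g_{u+1}g_u^{-1}$ is close to the identity and has output $\gamma$. If $\gamma_k\to\gamma$, we apply this to the first factor of $\gamma=(\gamma\gamma_k^{-1})\gamma_k$.

Let $\mathfrak p$ be the set of vector fields $\xi$, supported in the interior, such that $t\mapsto\exp(\mu(t)\xi)$ is pluggable for every smooth $\mu$. By the Trotter product formula, $\mathfrak p$ is a closed linear space. It is invariant under $\Diff_0(\Sigma)$, hence under brackets with arbitrary fields supported in the interior. By Lemma~\ref{lem:shear} it contains a field equal to $\partial_1$ near any given interior point. Taking a bracket, it also contains a field equal to $x_1\partial_1$ there. For $\xi=\xi^1\partial_1+\xi^2\partial_2$ supported near this point we conclude that
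\[
 [\partial_1,x_1\xi]-[x_1\partial_1,\xi]=\xi+\xi^1\partial_1
\]
belongs to $\mathfrak p$. The map $\xi\mapsto\xi+\xi^1\partial_1$ is onto. Using a partition of unity, we see that $\mathfrak p$ contains every field supported in the interior.

By Fourier expansion in $t$ and the product formula, $t\mapsto\exp(\xi_t)$ is pluggable for every smooth periodic family of fields $\xi_t$. A null-homotopic loop is obtained by integrating a time-dependent family of this kind. So it is a limit of finite products of such exponentials.
\end{proof}

\section{Models}\label{sec:models}

\subsection{Affine horseshoes}

All rectangles have their sides parallel to the axes of a chart. A \emph{vertical strip} of a rectangle is a subrectangle of full height which misses the two vertical sides. Horizontal strips are defined in the same way. Given two rectangles, an affine map is called
\begin{itemize}
\item a \emph{branch} if it preserves the axes and maps a vertical strip of the first rectangle onto a horizontal strip of the second;
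\item a \emph{flip} if it exchanges the axes and maps a vertical strip of the first onto a vertical strip of the second;
\item a \emph{turn} if it exchanges the axes and maps the first onto the second.
\end{itemize}
A vertical and a horizontal strip always cross. Hence for branches $\beta,\beta'$, flips $F,F'$, and a turn $\kappa$, with matching rectangles and on their natural domains,
\begin{equation}\label{eq:rules}
 \beta'^{-1}\kappa\beta,\quad F'\kappa F,\quad F^{-1}\quad\text{are flips, and}\quad\kappa F\quad\text{is a branch.}
\end{equation}

\begin{definition}
A map $G\in\Diff_0(\Sigma)$ has an \emph{affine horseshoe with $N$ symbols} if, in a chart containing $Q=[-1,1]^2$, there are disjoint vertical strips $Z_1,\dots,Z_N$ of $Q$ such that $G$ is affine near each $Z_a$ and $G|_{Z_a}$ is a branch from $Q$ to $Q$. We put $Z=\bigcup_aZ_a$ and $\Lambda=\bigcap_{n\in\bZ}G^n(Z)$.
\end{definition}

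The restriction $G|_\Lambda$ is a full shift on $N$ symbols. Let $Z_a^+$ be the dilation of $Z_a$ about its center by a factor slightly larger than $1$, the same for all $a$. These rectangles are disjoint, and $G$ is affine on them. Put $Z^+=\bigcup_aZ_a^+$.

\begin{lemma}\label{lem:markov}
Let $x\in Z_a^+$ be such that $x,\dots,G^{n-1}x\in Z^+$ and $G^nx\in Q$. Then the first coordinate of $x$ lies in the horizontal side of $Z_a$. If moreover its second coordinate lies in $[-1,1]$, then $x,\dots,G^{n-1}x\in Z$.
\end{lemma}

\begin{proof}
Use backward induction for the first coordinate and forward induction for the second.
\end{proof}

\subsection{Models and the inductive step}

From now on $M$ is as in Theorem~\ref{the:main}. By an \emph{action} we mean a smooth effective circle action without fixed points. It is free outside finitely many \emph{exceptional} orbits, whose isotropy groups are finite. On probability measures we use the metric $d(\mu,\mu')=\sum_{k\ge1}2^{-k}|\int\phi_k\,d\mu-\int\phi_k\,d\mu'|$, where the functions $\phi_k\colon M\to[0,1]$ span a dense subspace of $C(M)$. It is convex and bounded by $1$.

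Let $\rho$ be an action and $R=\rho_{p/q}$, where $q$ is coprime to $p$ and to the orders of the isotropy groups. Then $R$ generates a free action of $\bZ/q$. A \emph{box} for $R$ is an embedded copy $K=\Sigma\times[0,\ell]\subset M$ such that $K,R(K),\dots,R^{q-1}(K)$ are disjoint. Here $\Sigma$ is a compact surface, possibly disconnected, each component of which has nonempty boundary. The box need not be related to the orbits of $\rho$. We write $\widehat K=\bigcup_jR^j(K)$.

\begin{definition}[Model]
Let $m\ge1$, $\varepsilon>0$, and let $U\subset M$ be open. An \emph{$(m,\varepsilon,U)$-model} is a diffeomorphism $f=R\circ\Gamma$, where $\Gamma$ is supported in the interior of a box $K$ for $R$ and has the form $\Gamma(x,w)=(g_w(x),w)$ with $g_w\in\Diff_0(\Sigma)$, such that the following hold.
\begin{itemize}
\item[(M1)] On one component $\Sigma^*$ of $\Sigma$ there is a map $G$ having an affine horseshoe with $N\ge2$ symbols. The interval $[0,\ell]$ is divided into $8m$ intervals, the \emph{layers}. On $\Sigma^*$ we have $g_w=\id$ near their endpoints. Near an interior point $w_i$ of the $i$th layer we have $g_w=G$ if $i$ is odd and $g_w=G^{-1}$ if $i$ is even.
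\item[(M2)] There is a probability measure $\nu$ which is at distance less than $\varepsilon$ from every $f$-invariant probability measure carried by the orbit of a set $\Lambda\times\{w_i\}$, and from the measure on some periodic orbit outside $\widehat K$.
\item[(M3)] $U\not\subset\widehat K$.
\end{itemize}
The \emph{rate} of the model is $(\log N)/q$.
\end{definition}

Note that $f^q=\Gamma$ on $K$ and $f^q=\id$ outside $\widehat K$. In particular $h(f)$ is at least the rate.

\begin{proposition}[Inductive step]\label{pro:step}
Let $f$ be an $(m,\varepsilon,U)$-model with $m\ge100/\varepsilon$ and rate larger than $H$. Let $m'\ge1$, $\varepsilon'>0$, and a nonempty open set $U'$ be given. Then every $C^\infty$ neighborhood $\cN$ of $f$ contains an $(m',\varepsilon',U')$-model $f'$ with rate larger than $H$ such that
\begin{itemize}
\item[(a)] every $f'$-invariant probability measure is at distance less than $2\varepsilon$ from $\nu$;
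\item[(b)] every forward orbit of $f'$ meets $U$.
\end{itemize}
\end{proposition}

\subsection{General position}

The first lemma is the usual presentation of a ribbon surface by a diagram.

\begin{lemma}\label{lem:diagram}
Let $Y$ be a closed connected oriented three-manifold with an action generated by a vector field $X$. Let $K=\Sigma\times[0,\ell]\subset Y$ be embedded, with $\Sigma$ as above, and let $\Sigma^1,\Sigma^2$ be two components of $\Sigma$. After moving $K$ by a diffeomorphism isotopic to the identity and rescaling $[0,\ell]$, the following hold.
\begin{itemize}
\item[(i)] $K$ misses the exceptional orbits, and $X=\partial_w$ on $K$.
\item[(ii)] Every orbit crosses $K$ at most twice. The orbits which cross it twice form finitely many disjoint \emph{crossings}. Each consists of the orbits which leave $K$ through $D\times\{\ell\}$ and, after a constant time, enter it through $D'\times\{0\}$. Here $D,D'\subset\Sigma$ are disjoint closed discs, neither of which is a component of $\Sigma$.
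\item[(iii)] There is a \emph{distinguished crossing} with $D\subset\Sigma^1$ and $D'\subset\Sigma^2$.
\end{itemize}
\end{lemma}

We call the union of the arcs from $D\times\{\ell\}$ to $D'\times\{0\}$ a \emph{gap}.

\begin{proof}
The surface $\Sigma$ can be shrunk inside itself to a thin neighborhood of a graph. Place small discs around the vertices transversally to $X$, on different orbits, with $X$ and $\partial_w$ pointing to the same side. Push an edge of $\Sigma^1$ until it passes below an edge of $\Sigma^2$. In general position the edges miss the exceptional orbits, are nowhere tangent to $X$, and project to the orbit space with only transverse double points. Along each edge the normal fields $X$ and $\partial_w$ differ by an integer number of full twists, which we remove by adding small curls. Near each double point we make both edges horizontal in a local trivialization. Now thicken the graph slightly, and use the uniqueness of tubular neighborhoods and isotopy extension.
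\end{proof}

The second lemma places many thin copies of a surface inside a slightly larger one.

\begin{lemma}\label{lem:ribbons}
Let $\Sigma_2$ be a compact connected oriented surface with boundary, and let $\Sigma_1$ be obtained from it by removing a collar. Let $\Zin^+,\Zout^+\subset\inter\Sigma_1$ be disjoint rectangles and $\kappa\colon\Zout^+\to\Zin^+$ an orientation preserving turn. Let $D$ be a closed set not containing $\inter\Sigma_2$, and let $\iota$ be an orientation preserving embedding of $\Zin^+$ in $\inter(D\cap\Sigma_2)$. Then there are $h_1,\dots,h_m\in\Diff_0(\Sigma_2)$ such that the \emph{ribbons} $S_j=h_j^{-1}(\Sigma_1)$ and the \emph{squares} $P_0=h_1^{-1}(\Zin^+)$, $P_j=h_j^{-1}(\Zout^+)$ satisfy:
\begin{itemize}
\item[(i)] $h_1^{-1}=\iota$ on $\Zin^+$, and $h_{j+1}=\kappa h_j$ on $P_j$ for $1\le j<m$;
\item[(ii)] the squares are disjoint, $P_1,\dots,P_m$ miss $D$, and $P_j$ meets no ribbon other than $S_j$ and $S_{j+1}$ (where these exist);
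\item[(iii)] no point lies in three ribbons.
\end{itemize}
\end{lemma}

\begin{proof}
Choose the squares first. By the disc theorem there are maps $h_j$ satisfying~(i). The surface $h_j^{-1}(\Sigma_1)$ is a regular neighborhood of the union of $P_{j-1}$, $P_j$, and a graph. By isotopies fixing $P_{j-1}\cup P_j$, move these graphs off the other squares and into general position with respect to each other. Then shrink each surface to a thin neighborhood of its graph and its two squares.
\end{proof}

\section{The inductive step}\label{sec:step}

We prove Proposition~\ref{pro:step}. Fix $r$ such that $\cN$ contains a $C^r$ neighborhood of $f$. The order of the choices is important. We first choose a small $\eta>0$, depending on $\varepsilon$, $\varepsilon'$, $H$, and the rate. Then come the geometric data, including all cutoff functions and all intervals that will carry plugins or delays. Then we choose a small speed $s$, and finally a large number $T$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $T\to\infty$.

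\subsection{The action and the density}\label{sec:density}

For $y\in M$ put $e(y)=\frac1q\sum_{j=0}^{q-1}\delta_{f^j(y)}$. By~(M2) there is a nonempty open set $\cO\subset M\setminus\widehat K$ on which $d(e(y),\nu)<\varepsilon$. By~(M3) we may shrink $U$ so that it misses $\widehat K$.

Remove from $\Sigma^*\times[0,\ell]$ a thin slab, on which $\Gamma$ is the identity, between the layers $4m$ and $4m+1$. After rescaling $w$, this replaces $\Sigma^*$ by two copies $\Sigma^1,\Sigma^2$ with $4m$ layers each. We call these components \emph{active} and the others \emph{inert}. An inert component is regarded as a single layer. Intervals in $w$ always refer to the component under consideration.

The box embeds in the manifold $Y=M/\langle R\rangle$. Let $X$ generate the induced action on $Y$, with period $1$. An isotopy of $Y$ lifts to an isotopy of $M$ which commutes with $R$, and conjugating $\rho$ by it gives another action containing $R$. So we may assume that $K$ and $X$ satisfy the conclusions of Lemma~\ref{lem:diagram}.

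Choose $\Sigma_0\subset\Sigma_1\subset\Sigma_2\subset\Sigma$, each obtained from the next by removing a thin collar. We require that $\inter\Sigma_0$ contains the supports of all $g_w$ and the chart of the horseshoe. We also require that some orbit of the distinguished crossing meets $\inter\Sigma_2$ twice, and that neither disc of this crossing contains a component of $\inter\Sigma_2$.

Around each $w_i$ choose compact intervals $I_i\subset\inter J_i$ with $|J_i|<1/2$, such that $g_w=G^{\pm1}$ on $J_i$ and
\begin{equation}\label{eq:J}
 d\big(e(x,w),e(x,w_i)\big)<\eta\quad\text{for }(x,w)\in\Sigma_0\times J_i.
\end{equation}
On an active component choose smooth functions $\lambda_0,\lambda_1,\ldots\ge0$, finite in number, whose sum is at most $1$ and equals $1$ on $\Sigma_2$. We take $\lambda_0$ equal to $1$ on $\Sigma_0$ and supported in $\inter\Sigma_1$, and each of the others supported in a small closed disc in $\inter\Sigma\setminus\Sigma_0$. Let $\omega_0,\omega_1,\dots$ be bump functions with integral $1$, supported in disjoint subintervals of $\inter I_i$. Define the \emph{density} $a\colon Y\to[\eta,\infty)$ by
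\[
 a(x,w)=\eta+\sum_j\lambda_j(x)\omega_j(w)\ \text{ on each }\Sigma\times I_i,\qquad a=\eta\ \text{ elsewhere.}
\]

By a \emph{cylinder} we mean a small closed flow box for $X$. We choose three finite families of cylinders, all pairwise disjoint:
\begin{itemize}
\item[(C1)] the products of discs and subintervals that carry the functions $\lambda_j\omega_j$, $j\ge1$;
\item[(C2)] cylinders outside $K$ and the gaps, whose interiors meet every orbit of $X$;
\item[(C3)] cylinders outside $K$, whose interiors meet every orbit of $X$ and every orbit arc between two consecutive passages through $K$.
\end{itemize}
To obtain (C2) and (C3), cover by small transversal discs and slide these along the flow to make them disjoint.

The cylinders lie in the complement of $K_0=\Sigma_0\times[0,\ell]$, which is connected. Hence an isotopy of $Y$ supported outside $K_0$ moves the cylinders (C1) and (C2) into the projection of $\cO$, and the cylinders (C3) into the projection of $U$. Apply it to the action, the box, the density, and the cylinders. This does not change $f$ or the expression for $\Gamma$. So we may assume that each cylinder has a lift contained in $\cO$, respectively in $U$.

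\subsection{The speed}

Let $\chi=\chi_1^{2r}$, where $\chi_1\colon Y\to[0,1]$ is smooth, is supported in $\inter K$, and vanishes on every $\Sigma\times I_i$. On each component of $\Sigma_2$ we let $\chi_1$ depend only on $w$, and be equal to $1$ for $w$ in the set $\cF$ obtained from $[0,\ell]$ by deleting small neighborhoods of $0$, $\ell$, and the $I_i$. These neighborhoods are so small that $J_i$ begins and ends with an interval of $\cF$, and that each layer contains intervals of $\cF$ before and after the support of $w\mapsto g_w$. We call the latter intervals \emph{margins}. Put
\begin{equation}\label{eq:v}
 v=\chi v_0+\frac{1-\chi}{Ta}.
\end{equation}
On each component, $v_0=v_0(w)$ is the constant $s$, modified on finitely many disjoint subintervals of $\cF$. There are two kinds of modifications: $s$-adapted plugins in the margins, described below, and one delay in each $J_i$.

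Fix a point $w_*$ inside the first margin, before all modifications. On $\Sigma_2\times[0,\ell]$ we use the coordinates $(x,u)$, where $u=\int_{w_*}^wdw'/v(x,w')$. We call $t=u\bmod1$ the \emph{phase}. Since $\int_{I_i}a\,dw$ is constant on $\Sigma_2$, the function $u$ is independent of $x$, except when $w\in I_i$ and $x\notin\Sigma_0$. So $\Gamma$ preserves $u$.

Without the delay, the time needed to cross $J_i$ lies between $T$ and $(1+\eta/2)T+O(1)$. Put $n=\lceil(1+\eta)T\rceil$. By Lemma~\ref{lem:delay} we can choose the delay so that this time lies in $[n+3,n+4)$ and equals $|J_i|/s$ modulo $1$. The delay is at most $\eta T+O(1)$. All modifications change crossing times by integers. Hence on $\cF$, away from the modifications, the phase is $(w-w_*)/s\bmod1$, independently of $T$.

The plugins will either be independent of $T$, or come from Lemma~\ref{lem:shear} and have crossing time $O(T^{1/2})$. Therefore
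\begin{equation}\label{eq:v0}
 \|v_0\|_{C^r}\le C_2s,\qquad \frac1{v_0}=O(T),\qquad\int_0^\ell\frac{dw}{v_0}\le4m\eta T+o(T),
\end{equation}
where $C_2$ is independent of $s$ and $T$.

\subsection{The passage through the box}\label{sec:passage}

Let $\psi^t$ be the flow of $vX$, lifted to $M$. The new map will be
\[
 f'=f_0\circ\Theta,\qquad f_0=R\circ\psi^{1/q},
\]
where $\Theta$ is a perturbation of $\Gamma$ supported in the interior of $\Sigma_2\times[0,\ell]$. While an orbit of $f'$ runs through the $R$-orbit of this set, it visits $K$ once every $q$ iterates. The return is $\Theta$ followed by $u\mapsto u+1$, and we call it a \emph{step}. The map $\Theta$ will preserve $u$ wherever $|t|\ge1/100$. Composing all steps we get a diffeomorphism $\cP$ of $\Sigma_2\times\bT$, the \emph{passage map}.

We obtain $\Theta$ from $\Gamma$ by inserting the maps $\sigma$ of the plugins, and by inserting shifts. To define these, let $\Delta=T^{-A}$ with $A$ a large constant, and for $t$ near $0$ write $z=t/\Delta$. Let $\zeta\colon\bT\to[0,1]$ be supported in $|t|<1/100$ and equal to $1$ for $|t|\le1/200$. For a function $\xi$ supported in $\inter\Sigma_2$ the \emph{shift} by $\xi$ is
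\[
 \sh(\xi)(x,t)=(x,t+\Delta\zeta(t)\xi(x)).
\]
A shift can be inserted at any step, and different steps use disjoint supports. In the coordinates $(x,w)$ it is the flow $\psi$ for the time $\Delta\zeta(u)\xi(x)$, and the $C^r$ norm of $u(x,w)$ grows polynomially in $T$. Our functions will satisfy $\|\xi\|_{C^r}=O(T)$. So for $A$ large the shifts tend to the identity in $C^r$ as $T\to\infty$. Also, the sum of all shifts in one passage is $o(1)$. Hence they act by $z\mapsto z+\xi(x)$ along every orbit which comes near $z=0$.

\smallskip\noindent\emph{Layers.}
Group the layers of an active component into $2m$ consecutive pairs, the \emph{slots}. To each slot, and to each inert component, assign an open interval of phases, its \emph{cut}. We take the cuts pairwise disjoint. Those of one component lie in the interior of a closed interval in $[1/50,1/10]$, and we take these intervals disjoint for different components.

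Consider a layer of a slot, and lift the closed arc of phases outside the cut to $\bR$. For $t$ in this arc, the product of the maps $g_w$ along the layer has the form
\[
 B_+(t)\,G^{\pm n}B_-(t).
\]
Here the middle factor comes from $n$ consecutive steps in $J_i$, which we call the \emph{stay} in the layer. The smooth families $B_\pm(t)\in\Diff_0(\Sigma_0)$ do not depend on $T$. Extend $B_\pm^{-1}$ from the arc to null-homotopic loops in $\Diff_0(\Sigma_0)$, and insert these in the two margins by Proposition~\ref{pro:insert}. Now the layer acts by exactly $G^{\pm n}$ outside the cut, and by maps supported in $\Sigma_0$ on the cut. In the same way we make an inert component act by the identity outside its cut.

\smallskip\noindent\emph{Slots.}
Fix two symbols of the horseshoe, called ``in'' and ``out''. Let $c,\varphi$ be smooth functions with values in $[0,1]$, supported in $\inter\Sigma_1$, such that
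\[
\begin{aligned}
 c&=0\text{ on }Z,& c&=1\text{ on }\Sigma_0\setminus Z^+,\\
 \varphi&=0\text{ on }\Zin\cup\Zout,\quad& \varphi&=1\text{ on }\Sigma_0\setminus(\Zin^+\cup\Zout^+).
\end{aligned}
\]
Put $c_n=\sum_{i=0}^{n-1}c\circ G^i$, so that $0\le c_n\le n$.

Take the fixed point of $G$ in $\Zout$ as origin. Let $b_1,b_2$ be shear flows supported in $\inter\Zout$ which near the origin are $(x_1+\mu x_2,x_2)$ and $(x_1,x_2+\mu x_1)$, respectively. Put
\[
 \tau^\mu=b_1^{-\mu}b_2^\mu b_1^{-\mu},\qquad\tau=\tau^1.
\]
Then $\tau^0=\id$ and $\tau^{-\mu}=(\tau^\mu)^{-1}$. Near a small square $Q_0\subset\inter\Zout$ centered at the origin, $\tau$ is the rotation by a right angle.

Fix orientation preserving turns $\kappa\colon\Zout\to\Zin$ and $\kappa'\colon\Zin\to\Zin$. They extend to turns of the dilated rectangles. Apply Lemma~\ref{lem:ribbons} in both active components, with $D$ the disc of the distinguished crossing. We identify these two discs along the flow, which preserves orientation. We can therefore choose the embeddings $\iota$ so that the two squares $P_0$ are identified, and the two maps $h_1$ differ on them by $\kappa'$.

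Let $\gamma_0\colon\bR\to[0,1]$ be smooth, equal to $1$ for $|z|\le1/5$ and to $0$ for $|z|\ge1/4$. Let $\gamma_1\colon\bR\to[-1,1]$ be smooth and supported in $|z|<1/8$, with $8m'$ disjoint bumps which are alternately equal to $1$ and to $-1$ on some interval. For the component $\Sigma^\alpha$, $\alpha=1,2$, and for $1\le j\le m$ put
\[
 k=k(\alpha,j)=(-1)^{\alpha+j}(2j+\alpha),\quad
 E_j=\sh(3nk\varphi)\circ h_j,\quad
 \cG_j=G\circ\sh(\sgn(k)c),
\]
and
\begin{equation}\label{eq:W}
 \cW_j=E_j^{-1}\,\cG_j^{-n}\,\tau^{\gamma_0(z)}\,\cG_j^n\,E_j.
\end{equation}

A slot can be made to act by $\cW_j$ outside its cut. Indeed, we insert the constant loops $h_j^{\pm1}$ at its two ends by Proposition~\ref{pro:insert}. We insert the shifts at single steps and during the two stays. Between its two layers we insert the three factors of $\tau^{\gamma_0(z)}$ by Lemma~\ref{lem:shear}. Replacing $\gamma_0$ by $-\gamma_0$ gives $\cW_j^{-1}$. On its cut the slot preserves the phase and moves only points of the ribbon $S_j$.

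We let the $2m$ slots of $\Sigma^\alpha$ act by $\cW_1,\dots,\cW_m,\cW_m^{-1},\dots,\cW_1^{-1}$, in this order. In the middle we insert $h_m^{-1}\tau^{\gamma_1(z)}h_m$. This completes the definition of $\Theta$ and $v_0$.

On the cuts $\cP$ preserves the phase. Outside the cuts it is the identity on the inert components, and on $\Sigma^\alpha$ it equals
\begin{equation}\label{eq:A}
 \cA_\alpha=\Pi_\alpha^{-1}\,h_m^{-1}\tau^{\gamma_1(z)}h_m\,\Pi_\alpha,\qquad\Pi_\alpha=\cW_m\cdots\cW_1.
\end{equation}
In particular $\cP$ is the identity for $|t|\ge1/10$.

\subsection{Closing the drift}

We now change the density outside $K$. This does not affect $\cP$.

Suppose that an orbit of $f_0$ passes through $D\cap\Sigma_2$ with phase $t$ and then through $D'\cap\Sigma_2$, where $D,D'$ belong to a crossing. Its new phase is $t+t_D$ for a constant $t_D$. Indeed, the flow time between the two passages is constant, and arriving in a different set $R^j(K)$ only contributes a constant multiple of $1/q$. Increasing $a$ by $O(1/T)$ near the gaps, we add constant delays in $[0,1)$ to arrange that
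\begin{equation}\label{eq:offset}
 t_D=0\text{ at the distinguished crossing},\qquad t_D=1/2\text{ at all others}.
\end{equation}

Let $L_T(y)=\int_0^1d\theta/v(\exp(\theta X)y)$. On $K$ we have $1/v\le1/v_0+Ta$, and each orbit crosses $K$ at most twice. So~\eqref{eq:v0} gives
\[
 L_T\le2(4mT+4m\eta T)+\eta T+o(T)\le8m(1+2\eta)T.
\]
We claim that the derivatives of $L_T$ of order $k\le r$ are $O(T^{1+k/2r})$. The derivatives of $\chi$ of order $k$ are $O(\chi^{1-k/2r})$. Moreover $\chi v_0\le v$ and $1/v=O(T)$. By~\eqref{eq:v} this gives $\partial_x^kv=O(T^{k/2r}v)$ on $K$, and hence $\partial_x^k(1/v)=O(T^{1+k/2r})$. Integrating in $w$ proves the claim, since $1/v=Ta$ near $\partial K$ and outside $K$.

Choose $L\in[8m(1+2\eta)T,\,8m(1+3\eta)T]$ such that $q'=qL$ is an integer, coprime to the orders of the isotropy groups, with $pq'\equiv-1\bmod q$. Let $\omega\ge0$ be a smooth function supported in the cylinders (C2), with mean $1$ on every orbit of $X$. We replace $a$ by $a+\omega(L-L_T)/T$. Now the integral defining $L_T$ equals $L$ for every $y$.

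The new density is at least $\eta$, and its derivatives of order $k$ are $O(T^{k/2r})$. Therefore $\|1/(Ta)\|_{C^r}=O(T^{-1/2})$. By~\eqref{eq:v} and~\eqref{eq:v0}, and the bounds on the plugins and shifts, $f'$ is as $C^r$ close to $f$ as we wish if $s$ is small and then $T$ is large. In particular we may assume that $f'\in\cN$, and that
\begin{equation}\label{eq:close}
 d\Big(\frac1q\sum_{j=0}^{q-1}\delta_{f'^j(y)},\,e(y)\Big)<\eta\quad\text{for all }y\in M.
\end{equation}

On $M$ we have $\psi^L=\rho_{1/q}$. So $\rho'_\theta=\psi^{q'\theta}$ is an action with the same isotropy groups as $\rho$, and
\[
 f_0=\psi^{pL+1/q}=\rho'_{p'/q'},\qquad p'=(pq'+1)/q.
\]
Here $p'$ is coprime to $q'$, because $qp'-pq'=1$.

\subsection{Bands}

By~\eqref{eq:W}, the map $\cW_j$ is supported in the $\cW_j$-invariant set
\[
 \cB_j=\Big\{(h_j^{-1}x,z)\colon G^nx\in\Zout,\ \big|z+\sgn(k)\big(3n|k|\varphi(x)+c_n(x)\big)\big|\le\tfrac14\Big\},
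\]
which we call a \emph{band}. It lies over the ribbon $S_j$. Call $x$ \emph{clean} if $x,\dots,G^{n-1}x\in Z$ and $\varphi(x)=0$. We continue to identify the two active components along the distinguished crossing.

\begin{lemma}\label{lem:bands}
Suppose that two different bands have a common point. Then they are consecutive bands of one component, or the first bands of the two components. The point lies over their common square, and for both bands the corresponding point $x$ is clean.
\end{lemma}

\begin{proof}
Let $k,k'$ be the weights of the bands and $x,x'$ the corresponding points. Both orbits end in $\Zout$, so they lie in $\Sigma_0$. Note that $|k|\ne|k'|$.

Suppose first that $k,k'$ have the same sign. By Lemma~\ref{lem:ribbons}(ii), two ribbons which meet in a square have weights of opposite signs. Hence the point is not over a square, and $\varphi(x)=\varphi(x')=1$. The two inequalities for $z$ then give $3n\le n+1/2$, which is false.

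So the signs are opposite, and the two inequalities give
\[
 3n|k|\varphi(x)+c_n(x)+3n|k'|\varphi(x')+c_n(x')\le\tfrac12.
\]
Thus $\varphi(x),\varphi(x')<1$, and the point lies over a square of both ribbons. This proves the first assertions. Also $c_n(x),c_n(x')<1$, so both orbit segments lie in $Z^+$. By Lemma~\ref{lem:markov}, the first coordinates of $x$ and $x'$ lie in the horizontal sides of the undilated rectangles $\Zin$ or $\Zout$. But $x$ and $x'$ differ by a turn between these rectangles. So their second coordinates lie in $[-1,1]$, and Lemma~\ref{lem:markov} shows that both points are clean.
\end{proof}

Consider an orbit passing through an active component. We say that it is \emph{idle} in a slot if both of its stays there take place outside $\Sigma_1$. We say that it is \emph{clean} in a slot if both stays follow, forward or backward, the orbit segment of a clean point.

\begin{lemma}\label{lem:twelve}
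In each passage through an active component, an orbit is idle or clean in all but at most $12$ slots.
\end{lemma}

\begin{proof}
In a slot belonging to $S_j$, an orbit which enters outside $S_j$ is idle. Recall that each point lies in at most two ribbons.

If the phase lies in a cut, then only one slot can move the point. Each of its two positions lies in the ribbons of at most four slots, so there are at most nine exceptions.

Otherwise consider the first $m$ slots. The point moves only in those slots in whose band it lies. Between two successive slots of this kind it lies in both bands. By Lemma~\ref{lem:bands} these slots are consecutive, and the orbit is clean in all of them except possibly the first and the last. Before the first and after the last the point does not move, which accounts for at most two further exceptions each. This gives at most six exceptions. The same argument applies to the last $m$ slots.
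\end{proof}

For $(x,z)\in\Zout\times[-\frac16,\frac16]$ put $i_\alpha(x,z)=\Pi_\alpha^{-1}(h_m^{-1}x,z)$, and let $V_\alpha$ be the image of $i_\alpha$. By~\eqref{eq:A}, $\cA_\alpha$ is supported in $V_\alpha$, and in these coordinates it is $(x,z)\mapsto(\tau^{\gamma_1(z)}x,z)$.

\begin{lemma}\label{lem:product}
There is a partially defined map $\Phi$ of $\Zout$, independent of $z$, such that $i_1(x,z)=i_2(x',z')$ if and only if $x'=\Phi(x)$ and $z'=z$. The points $x$ and $x'$ in this relation are clean.
\end{lemma}

\begin{proof}
A point outside all bands is fixed by $\Pi_\alpha$, and $P_m$ misses the crossing. So a common point of $V_1$ and $V_2$ lies in a band of each component. By Lemma~\ref{lem:bands} it lies in both first bands.

Follow it through $\cW_1,\dots,\cW_m$ in the first component. As in the previous proof, it lies in the bands $\cB_1,\dots,\cB_j$ in turn, for some $j$, and in no later band. It ends over $P_m$, which meets only $S_m$, so $j=m$. By Lemma~\ref{lem:bands} all stays are clean, except possibly the last. For the last we have $x\in\Zout$ and $|z|\le1/6$, hence $c_n(x)<1$, and $x$ is clean by Lemma~\ref{lem:markov}. The same holds in the second component.

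Therefore all shifts along the way vanish. So $z=z'$, and every slot applies $\tau^{\gamma_0(z)}=\tau$. The same itinerary is then valid for every $z\in[-\frac16,\frac16]$.
\end{proof}

\subsection{The new box}

For small $s$, the set $\cC=\Sigma_2\times\{|u|\le1/2\}$ lies before the support of $\Theta$. Let $\Gamma_1$ be the diffeomorphism of $M$ which equals $\cP$ on $\cC$ and the identity elsewhere, and put $R_1=f'\Gamma_1^{-1}$.

The map $R_1$ differs from $f_0$ only inside the box, and its passage map is the identity. This makes it conjugate to $f_0$. Indeed, for $y\in\widehat K$ define $C(y)=R_1^jf_0^{-j}(y)$, where $j\ge0$ takes $y$ back to the beginning of its passage, before $\cC$ and the support of $\Theta$. Then $C$ is the identity near $\partial\widehat K$ and on $\cC$. Extended by the identity, it is a diffeomorphism with $R_1=Cf_0C^{-1}$.

Let $K_1\subset\cC$ be the union of $V_1$, $V_2$, and, for each component of $\Sigma_2$, the product of this component with the closed interval containing its cuts. Then $\Gamma_1$ is supported in $K_1$. Two points of $\cC$ lie on the same $R_1$-orbit exactly when they lie on the same $f_0$-orbit. An orbit of $f_0$ has at most one point with $|u|\le1/10$ in each passage through $K$. So~\eqref{eq:offset} and the disjointness of the cuts imply:
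\begin{equation}\label{eq:orbits}
\parbox{0.85\textwidth}{two different points of $K_1$ on one $R_1$-orbit are a point $y\in V_1$ over the distinguished crossing and the point $R_1^l(y)\in V_2$ identified with it.}
\end{equation}
Here $0<l<q'$ is a fixed integer.

Regard $\cA_1,\cA_2$ as maps of $M$ supported in $V_1,V_2$. Write $\Gamma_1=\Gamma_{\rm cut}\cA_1\cA_2$, with disjoint supports, and put $\cA_2^{(j)}=R_1^{-j}\cA_2R_1^j$. By~\eqref{eq:orbits}, $\cA_2^{(j)}$ commutes with $\Gamma_{\rm cut}$ and $\cA_1$ for $0\le j<l$. Also $\cA_2^{(j)}R_1=R_1\cA_2^{(j+1)}$. Hence $C'=\cA_2^{(l-1)}\cdots\cA_2^{(0)}$ satisfies
\[
 C'f'C'^{-1}=R_1\Gamma',\qquad\Gamma'=\cA_2^{(l)}\Gamma_{\rm cut}\cA_1.
\]
Let $K_2$ be obtained from $K_1$ by replacing $V_2$ with $R_1^{-l}(V_2)$. It contains the support of $\Gamma'$. By~\eqref{eq:orbits} its $q'$ iterates under $R_1$ are disjoint, so $C'$ is the identity on $K_2$. We conclude that
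\[
 f'=R'\Gamma',\qquad R'=C'^{-1}R_1C'.
\]
The map $R'$ is the element $p'/q'$ of an action conjugate to $\rho'$, and the $R'$-iterates of $K_2$ are disjoint.

By Lemma~\ref{lem:product}, the union of the interiors of $V_1$ and $R_1^{-l}(V_2)$ is a product $\Sigma^\circ\times(-\frac16,\frac16)$. Here $\Sigma^\circ$ is the surface obtained by gluing two copies of $\inter\Zout$ by $\Phi$. We will see below that the overlap is nonempty, so $\Sigma^\circ$ is connected. It is not compact, because clean points avoid a neighborhood of the vertical sides of $\Zout$. Choose a compact connected subsurface $\Sigma'^*\subset\Sigma^\circ$ whose interior contains both copies of the supports of $b_1$ and $b_2$.

The new box $K'$ is the union of $\Sigma'^*\times[-\frac17,\frac17]$ and the products over the cuts in $K_1$, with all intervals rescaled to a common length. On $K'$ the map $\Gamma'$ has the required form. On $\Sigma'^*$ we have
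\[
 g'_z=\tau_2^{\gamma_1(z)}\tau_1^{\gamma_1(z)},
\]
where $\tau_\alpha^\mu$ is $\tau^\mu$ acting in the copy $\alpha$ of $\Zout$. Put $G'=\tau_2\tau_1$. Where $\gamma_1=1$ we have $g'_z=G'$. Where $\gamma_1=-1$ we have $g'_z=\tau_2^{-1}G'^{-1}\tau_2$. Changing the coordinates of the box by a $z$-dependent element of $\Diff_0(\Sigma'^*)$, we make the latter equal to $G'^{-1}$. This gives the $8m'$ layers in~(M1).

We check (M3). After shrinking $U'$, we may assume that it lies either inside or outside the $R$-orbit of $\Sigma_2\times[0,\ell]$. It contains a segment of an orbit of $X$, and $\psi$ needs time more than $2$ to run through this segment if $v$ is small. If this orbit misses $\Sigma_2\times[0,\ell]$, the points of the segment are outside the orbit of $K'$. Otherwise they have all possible phases in their current or next passage. Choose one whose phase is at distance more than $1/10$ from both $0$ and $1/2$. By~\eqref{eq:offset} its $f'$-orbit never meets $K_1$. So it lies outside the orbit of $K'$.

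\subsection{The new horseshoe}

Let $\mu$ be the uniform Bernoulli measure on $\Lambda$. Put
\[
 \nu_i=\int e(x,w_i)\,d\mu(x),\qquad\nu'=\frac1{8m}\sum_{i=1}^{8m}\nu_i.
\]
Call a word of length $n$ \emph{typical} if $\frac1n\sum_{j=0}^{n-1}e(G^jx,w_i)$ is within $\eta$ of $\nu_i$ for every $i$ and every $x$ with this itinerary in $Z$. By the ergodic theorem and uniform continuity, the proportion of typical words tends to $1$ as $n\to\infty$.

Fix $k_0$ so large that the following holds. For a word which ends with $k_0$ symbols ``out'', the horizontal strip that is the image of $G^n$ meets $Q_0$ in a horizontal strip of $Q_0$. For a word which begins with $k_0$ symbols ``out'', its vertical strip meets $Q_0$ in a vertical strip of $Q_0$. An \emph{entrance word} is a typical word which begins with ``in'' and ends with $k_0$ symbols ``out''. An \emph{exit word} is a typical word which begins and ends with $k_0$ symbols ``out''. For large $n$ there are at least $\frac12N^{n-2k_0}$ words of each kind.

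An entrance word gives a branch of $G^n$ from $\Zin$ to $Q_0$, and an exit word gives one from $\Zout$ to $Q_0$. The functions $c$ and $\varphi$ vanish along them. By~\eqref{eq:W} and~\eqref{eq:rules}, each pair of such words gives a flip from $\Zin$ to $\Zout$ by which $h_j\cW_jh_j^{-1}$ acts at all levels $|z|\le1/5$.

Consecutive slots are joined by the turn $\kappa$. So any choice of $2m$ words gives a flip $F$ from $\Zin$ to $Q_0$ by which $h_m\Pi_\alpha h_1^{-1}$ acts. The two components are joined by the turn $\kappa'$. So any choice of $4m$ words gives a flip $F_2\kappa'F_1^{-1}$ from $Q_0$ to $Q_0$ which is a restriction of $\Phi$; we call these flips \emph{typical}.

In the first copy of $\Zout$ we have $G'=\Phi^{-1}\tau\Phi\tau$ wherever the right side is defined. Thus any two typical flips $\Phi_1,\Phi_2$ give a restriction of $G'$ of the form $(\Phi_2^{-1}\tau\Phi_1)\tau$. By~\eqref{eq:rules} this is a branch from $Q_0$ to $Q_0$, after we rotate the chart by $\tau$. Different choices of words give disjoint strips. All points visited along these compositions are interior to the rectangles $Z_a$, so the affine formulas persist near the strips.

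Hence $G'$ has an affine horseshoe $\Lambda'$ with $N'\ge(\frac12N^{n-2k_0})^{8m}$ symbols, which completes~(M1). Since $n\ge T$ and $q'\le8mq(1+3\eta)T$, the new rate satisfies
\[
 \frac{\log N'}{q'}\ge\frac{\log N}{(1+3\eta)q}-o(1)>H.
\]

We check~(M2). Consider an orbit of $f'$ in the new horseshoe of a layer where $\gamma_1=\pm1$. In each period $q'$ it passes once through $\Sigma^1$ and once through $\Sigma^2$. It enters and leaves both of them in the domain of a typical flip. So it makes one stay in each of the $8m$ old layers, and every stay follows a typical word. These stays occupy a proportion at least $1-3\eta$ of the period. By~\eqref{eq:J} and~\eqref{eq:close}, the empirical measure of the period is within $6\eta+o(1)<\varepsilon'$ of $\nu'$.

For the periodic orbit, take $x$ in the domain of a typical flip and $z\in(\frac16,\frac15)$, and consider the point $\Pi_1^{-1}(h_m^{-1}x,z)\in\cC$. In each active component it follows typical words through the first $m$ slots and retraces them in the last $m$ slots, because $\gamma_1(z)=0$. Its orbit misses $K_1$. So it is periodic and lies outside the orbit of $K'$, and the same estimate applies to it. This proves that $f'$ is an $(m',\varepsilon',U')$-model.

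\subsection{Distribution of all orbits}

Outside $\widehat K$ we have $f'=f_0$ and $v\le1/(\eta T)$. By~(C3), every forward orbit of $f'$ crosses a cylinder of this family along a segment whose length is bounded below independently of $T$. So it spends more than $q$ consecutive iterates over this cylinder, and visits each of its lifts. This proves~(b).

To prove~(a), consider any orbit segment of length $q'$. We measure time in steps of $q$ iterates, so its duration is $L\ge8mT$. Between its visits to $K_1$ the segment follows $R_1$. By~\eqref{eq:orbits} there are at most three such visits. Each of the at most four remaining pieces enters the box at most twice. Hence the segment consists of at most nine passages through the box and at most ten arcs outside it, some of which may be incomplete.

Call a time \emph{good} if it is spent over a cylinder (C1) or (C2), or in a stay of a clean slot. By Lemma~\ref{lem:twelve}, the slots which are neither idle nor clean take time at most $24n+O(1)$ in each passage. By the definition of $a$ and by~\eqref{eq:v0}, the remaining time of a passage which is not good is at most $4m\eta T+\eta T+o(T)$. This bound also covers the inert components and the collar $\Sigma\setminus\Sigma_2$. On an outside arc the time which is not good is at most $\eta T+O(1)$. So, for large $T$, the proportion of time which is not good is at most
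\[
 \frac{9\cdot24\,n}{8mT}+9\eta\le\frac{54}m+9\eta.
\]

The good times form a bounded number of intervals. Over a cylinder (C1) or (C2) the orbit lies in the $f$-orbit of $\cO$. By~\eqref{eq:close}, every block of $q$ iterates there has empirical measure within $\varepsilon+\eta$ of $\nu$.

In a stay of a clean slot the orbit follows a segment $x,\dots,G^{n-1}x$ in $Z$. As $n\to\infty$, every limit of the measures $\frac1n\sum_je(G^jx,w_i)$ along such segments is $f$-invariant and carried by the orbit of $\Lambda\times\{w_i\}$. By~(M2), \eqref{eq:J}, and~\eqref{eq:close}, the empirical measure of the stay is within $\varepsilon+3\eta$ of $\nu$ for large $T$.

By convexity, the empirical measure of every orbit segment of length $q'$ is within
\[
 \varepsilon+\frac{54}m+12\eta+o(1)<2\varepsilon
\]
of $\nu$, since $m\ge100/\varepsilon$ and $\eta$ is small. Every invariant measure is an average of such empirical measures. This proves~(a), and with it Proposition~\ref{pro:step}.\qed

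\section{Proofs}\label{sec:proofs}

We use the theorem of Yomdin and Newhouse~\cite{Yom87,New89} that topological entropy is upper semicontinuous on the space $\Diff^\infty(M)$ of $C^\infty$ diffeomorphisms of a closed manifold.

\begin{proof}[Proof of Theorem~\ref{the:main}]
Dividing by its kernel, we may assume that the given circle action is effective. Take $p=0$ and $q=1$, so that $R=\id$. Let $K$ be a small box over a disc. Let $G$ be a map of the disc, isotopic to the identity with compact support, having an affine horseshoe with $N>e^H$ symbols. Choose a family $g_w$ as in~(M1) with $m_0=50$. Condition~(M2) is trivial for $\varepsilon_0=2$. With $U_0=M$ we get an $(m_0,\varepsilon_0,U_0)$-model $f^{(0)}$ of rate larger than $H$.

Let $U_1,U_2,\dots$ be a basis of nonempty open sets of $M$, and put $\varepsilon_k=1/k$ and $m_k=100k$. Fix a complete metric on $\Diff^\infty(M)$. Proposition~\ref{pro:step} gives inductively $(m_k,\varepsilon_k,U_k)$-models $f^{(k)}$ of rate larger than $H$, with measures $\nu^{(k)}$ as in~(M2), such that $f^{(k+1)}$ has the following two properties:
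\begin{itemize}
\item all its invariant measures are at distance less than $2\varepsilon_k$ from $\nu^{(k)}$;
\item all its forward orbits meet $U_k$.
\end{itemize}
By compactness both properties are open. So they hold on a closed ball around $f^{(k+1)}$ of radius at most $2^{-k}$. At each stage we choose the new model and its ball inside the interior of the previous ball.

The limit $f=\lim_kf^{(k)}$ lies in all of these balls. Its set of invariant measures has diameter at most $4\varepsilon_k$ for every $k$, so $f$ is uniquely ergodic. Its forward orbits meet every $U_k$, so $f$ is minimal. Finally, $h(f)\ge\limsup_kh(f^{(k)})\ge H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exc}]
For $f$ as in Theorem~\ref{the:main} we have $\omega_f(x)=M$ for every $x$. So all exceptional sets of nonempty sets are empty. By the variational principle the invariant measure has entropy $h(f)>0$. An ergodic measure of positive entropy for a Lipschitz map has positive Hausdorff dimension, because Bowen balls of length $n$ contain metric balls whose radius decays at most exponentially in $n$.
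\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:dim}]
Diffeomorphisms of the circle have zero entropy. Smooth surface diffeomorphisms with positive entropy have periodic orbits~\cite{Kat80}. So $d\ge3$ is necessary.

Let $f$ be given by Theorem~\ref{the:main} on $\bT^3$, with invariant measure $\mu$. The system $(f,\mu)$ has only countably many eigenvalues. Hence its product with almost every translation of $\bT^{d-3}$ is ergodic for $\mu\times{\rm Leb}$. Every invariant measure of this product projects to $\mu$, so the average of its translates under $\bT^{d-3}$ is $\mu\times{\rm Leb}$. By ergodicity the measure itself is $\mu\times{\rm Leb}$. Thus the product is uniquely ergodic with full support, hence minimal, and its entropy is $h(f)>0$.

The suspensions of these maps give the required flows in every dimension $d\ge4$. Smooth flows in dimension at most two have zero entropy. In dimension three a minimal flow has no singularities, and a smooth nonsingular flow with positive entropy has closed orbits~\cite{Kat80,LimSar19}.
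\end{proof}

\end{document}
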